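# Border rank: exponential degeneration order, equations of exponential degree, and NP-hardness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three lower bounds for the border rank of complex 3-tensors. There are $m\times m\times m$ tensors of border rank $m$ all of whose optimal border decompositions have order $2^{\Omega(m^{1/6})}$, so the exponential upper bound of Lehmkuhl and Lickteig (1989) cannot be made polynomial. The variety of tensors of border rank at most $r$ cannot be defined, even set-theoretically, in degree $2^{\sqrt r/4}$ for large $r$. Finally, computing border rank is NP-hard. The proofs grow out of Derksen and Makam's method of planting a toric problem with exponentially large solutions inside a non-toric one.

## 1. Results

We work over $\mathbb C$. Let $\sigma_r$ be the closure of the set of tensors of rank at most $r$ in $\mathbb C^a\otimes\mathbb C^b\otimes\mathbb C^c$. The border rank $\underline R(T)$ is the least $r$ with $T\in\sigma_r$.

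### Order of approximation

Let $r=\underline R(T)$. The *degeneration order* $\operatorname{ord}(T)$ is the least $q$ for which there are vectors with entries in $\mathbb C[\varepsilon]$ such that
$$\sum_{\rho=1}^r u_\rho(\varepsilon)\otimes v_\rho(\varepsilon)\otimes w_\rho(\varepsilon)=\varepsilon^qT+O(\varepsilon^{q+1}).$$
The *error degree* $\operatorname{edeg}(T)$ is the least degree of a polynomial curve $T(\varepsilon)$ with $T(0)=T$ that has rank at most $r$ for all but finitely many $\varepsilon$.

Lehmkuhl and Lickteig [LL] proved $\operatorname{ord}(T)\le 3^{(a+b+c-3)r}$. This is still the best general bound, and $\operatorname{edeg}\le2\operatorname{ord}$; see [GKO]. Dutta and Lysikov [DL, Open question 1] ask for better bounds on error degrees.

Ganesh, Koiran and Oliveira [GKO] recently proved polynomial bounds for special classes. These include $m\times m\times k$ tensors of border rank $m$ with an invertible slice, provided that $k=3$ or that a regularity condition holds. They ask how far such bounds extend to more slices. To my knowledge, no superpolynomial lower bound was known for any family of 3-tensors.

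**Theorem 1.** *For every sufficiently large prime $p$ there is a commutative unital algebra of dimension $m=p^6$, defined over $\mathbb Q$, whose structure tensor $T$ satisfies*
$$\underline R(T)=m,\qquad \operatorname{ord}(T)\ge 2^{p-3},\qquad \operatorname{edeg}(T)\ge 2^{p-3}/m.$$

Padding with zeros and using [LL], the worst-case order and error degree in format $m\times m\times m$ are both $2^{m^{\Theta(1)}}$. Polynomial bounds fail even for concise tensors of minimal border rank with an invertible slice.

### Degrees of equations

Draisma and Kuttler [DK] proved that $\sigma_r$ is defined set-theoretically in some degree $d(r)$ independent of the format. The standard lower bound is $d(r)\ge r+1$ [LM], and I know of no earlier superpolynomial one. Equations of polynomially bounded degree exist in a wide range of parameters [KV], and some of them even distinguish secant varieties from cactus varieties [DoM]. We show that such equations do not suffice.

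**Theorem 2.** *For every sufficiently large $r$ there is an explicit $r\times r\times r$ tensor $T$, with integer entries in $[0,2^{32}]$, such that $\underline R(T)>r$ and every polynomial of degree at most $2^{\sqrt r/4}$ that vanishes on $\sigma_r$ also vanishes at $T$.*

### Computational complexity

Tensor rank is NP-hard [Hå, HL], and is in fact equivalent to the existential theory of the field [SS, Sh]. NP-hardness is also known for border completion rank [BIJL] and for general orbit closure containment [BILPS]. These results do not cover border rank itself, whose hardness was, as far as I know, open.

**Theorem 3.** *Given $T\in\mathbb Q^N\otimes\mathbb Q^N\otimes\mathbb Q^r$, it is NP-hard to distinguish the case that $T$ has rank $r$ over $\mathbb Q$ from the case that $\underline R(T)>r$ over $\mathbb C$. In particular, computing real or complex border rank is NP-hard.*

### Method and scope

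Derksen and Makam [DM] prove exponential degree bounds for invariants in two steps. A short chain of cubic monomials gives a system of torus weights whose primitive relation is exponentially large. A rigid auxiliary object, namely a closed orbit whose stabilizer is that torus, then reduces the problem of interest to the toric one.

We follow this scheme, replacing their use of the Grosshans principle by slicing arguments suited to $\sigma_r$.

- For Theorem 2 we restrict to tensors fixed by a large diagonal group. There, membership in $\sigma_r$ becomes a binomial system that performs repeated squaring.
- Theorem 3 uses the same membership criterion, with secret sharing in place of the group orbit.
- For Theorem 1 the chain $x_{i-1}x_i^2$ defines a grading with exponentially large denominators. Auxiliary variables make an algebra so rigid that every smoothing must follow this grading.

The exponents $1/6$ and $1/2$ are not claimed to be optimal. Theorem 1 concerns decompositions with exactly $\underline R(T)$ terms, and its algebra is obtained by random and generic choices.

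Sections 2, 3 and 4–5 each have their own notation.

## 2. Proof of Theorem 2

**Lemma 4.** *Let $T\in A\otimes B\otimes C$, let $E=T(C^*)\subset A\otimes B$, and let $r=\dim E\ge 1$.*

*(a) If $E$ is spanned by rank-one matrices, then $T$ has rank $r$.*

*(b) If $\mathbb PE$ meets the Segre variety in a finite, possibly empty, scheme of length less than $r$, then $\underline R(T)>r$.*

*Proof.* For (a), expand the slices of $T$ in a rank-one basis of $E$.

For (b), suppose $T_k\to T$ with each $T_k$ of rank at most $r$. For large $k$, the space $E_k=T_k(C^*)$ has dimension at least $r$ and lies in the span of $r$ rank-one matrices. So it has a rank-one basis of size $r$, and $E_k\to E$ in the Grassmannian.

The family of intersections $\mathbb PE'\cap\mathrm{Segre}$ is proper over the Grassmannian. It is therefore finite over a neighbourhood of $E$, and its fibre length is upper semicontinuous there. Hence $\mathbb PE_k$ contains fewer than $r$ rank-one points for large $k$, a contradiction. ∎

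Let $n\ge6$, $G=(\mathbb Z/2^n)^5$ and $\tau=(1,1,1,1,1)\in G$. Let $e_1,\dots,e_5$ be the standard generators. Put
$$\Sigma=\{x\in\mathbb Z_{\ge0}^5:\textstyle\sum_l x_l\le8\},\qquad X=\Sigma\cup\{2^ie_l: 0\le i<n,\ 1\le l\le5\}\subset G.$$
Then $N:=|X|=5n+1267$. Let $Z$ be the image of $X+X$ in $G/\langle\tau\rangle$, and let $r_n=|Z|$. The sums $2^ie_1+2^je_2$ are distinct modulo $\tau$, so $n^2\le r_n\le N(N+1)/2$.

Choose a representative $\tilde s\in X+X$ for each $s\in Z$. If $x,x'\in X$ and $x+x'$ has class $s$, then
$$x+x'=\tilde s+k(x+x')\,\tau\quad\text{for a unique integer } k(x+x')\in[-16,16].$$
Indeed, write $\tilde s=x''+x'''$ with $x'',x'''\in X$. An element of $X\setminus\Sigma$ has only one nonzero coordinate. So in one of the five coordinates, all of $x,x',x'',x'''$ have entries in $[0,8]$, and that coordinate determines $k$.

Let $E_s(t)$ be the symmetric $X\times X$ matrix whose $(x,x')$ entry is $t^{16+k(x+x')}$ if $x+x'$ has class $s$, and is $0$ otherwise. Let $T(t)$ be the $N\times N\times r_n$ tensor with these slices. Its entries have degree at most $32$ in $t$. For $t\ne0$ the slices have disjoint nonempty supports, so their span $E(t)$ has dimension $r_n$.

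**Lemma 5.** *Let $t\neq0$. If $t^{2^n}=1$, then $E(t)$ is spanned by rank-one matrices. Otherwise it contains none.*

*Proof.* Suppose $t^{2^n}=1$. The characters $\psi$ of $G$ with $\psi(\tau)=t$ form a coset of the character group of $G/\langle\tau\rangle$. For each of them,
$$\big(\psi(x)\psi(x')\big)_{x,x'}=t^{-16}\sum_{s\in Z}\psi(\tilde s)E_s(t).$$
By orthogonality of characters, the matrix $(\psi(\tilde s))_{\psi,s}$ has rank $r_n$. So these rank-one matrices span $E(t)$.

Conversely, a rank-one matrix in $E(t)$ is symmetric, hence of the form $vv^{\mathsf T}$. The product $v_xv_{x'}$ depends only on $x+x'\in G$. Also $v_\tau v_0=tv_0^2$, because $k(\tau)-k(0)$ is congruent to $1$ modulo $2^n$ and has absolute value at most $32$.

Suppose $v_0=0$. The identity $v_x^2=v_0v_{2x}$ shows that $v$ vanishes at all $2^ie_l$. So $v$ vanishes outside $\Sigma$ and at the vertices of $\Sigma$. Every other point of $\Sigma$ is the midpoint of two distinct points of $\Sigma$, and if $v$ is nonzero at the midpoint then it is nonzero at both. Thus the support of $v$ has no extreme point, and $v=0$, a contradiction.

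We may therefore scale so that $v_0=1$. Repeated squaring gives $v_{e_l}^{2^n}=v_0=1$. Moreover $t=v_\tau=\prod_lv_{e_l}$, since all partial sums of the $e_l$ lie in $\Sigma$. Hence $t^{2^n}=1$. ∎

*Proof of Theorem 2.* Given large $r$, take $n=\lfloor(\sqrt{2r}-1268)/5\rfloor$. Then $N\le r_n\le r$ and $n-5>\sqrt r/4$. Let $T'(t)$ be the direct sum of $T(t)$ and the unit tensor of size $r-r_n$, padded with zeros to format $r\times r\times r$. By Lemmas 4 and 5, $T'(t)\in\sigma_r$ whenever $t^{2^n}=1$.

Up to scalars, the only rank-one matrices in the slice space of $T'(2)$ are the $r-r_n$ new diagonal matrix units. The tangent space to the Segre cone at such a unit consists of the matrices supported in its row and column. It meets the slice space only in the line spanned by that unit. So the intersection is reduced, of length $r-r_n<r$, and Lemma 4 gives $\underline R(T'(2))>r$.

If $F$ vanishes on $\sigma_r$ and $\deg F<2^{n-5}$, then $F(T'(t))$ has degree less than $2^n$ and has $2^n$ roots. It is therefore zero, and $F(T'(2))=0$. ∎

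## 3. Proof of Theorem 3

In Section 2 we could write down the span of the matrices $vv^{\mathsf T}$, over all solutions $v$, without knowing whether a solution exists. We now arrange the same for an NP-complete problem. The encoding uses the local simulation idea of private circuits and zero-knowledge proofs [ISW, IKOS].

It is NP-complete to decide whether a system of equations $Q=0$ over $\mathbb F_2$ is solvable, where each $Q$ has degree at most two and involves at most three of the variables $z_1,\dots,z_n$. To see this, encode a circuit of NAND gates.

Given such a system, substitute $z_a=z_{a,1}+\dots+z_{a,9}$, and call the new variables *shares*. Let $V=\{1,\dots,9\}^2$. Write each equation as $Q=\sum_{\nu\in V}Q_\nu$, where $Q_{(j,l)}$ involves only the $j$-th and $l$-th shares of the variables of $Q$. For each $Q$, introduce a variable $\phi_{Q,\{\nu,\nu'\}}$ for every edge of the complete graph on $V$. Impose the constraints
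$$\sum_{\nu'\ne\nu}\phi_{Q,\{\nu,\nu'\}}=Q_\nu\qquad\text{for all }Q\text{ and }\nu.\tag{1}$$
Each constraint involves at most $86$ variables, which form its *scope*.

On a connected graph, prescribed vertex sums over $\mathbb F_2$ can be realized by edge labels exactly when their total is zero. So (1) is solvable exactly when the original system is.

**Lemma 6.** *If (1) is solvable, there is a probability distribution on its solutions with the following property. For any set of at most four constraints, the restriction to the union of their scopes is uniform among the assignments satisfying those constraints.*

*Proof.* Fix a solution $z$ of the original system. Choose shares uniformly subject to their sums being $z$. Then choose the edge labels uniformly subject to (1).

Four constraints involve at most eight shares of each $z_a$. The shares they involve are therefore independent and uniform.

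Now condition on all shares. For a given $Q$, let $V_0\subset V$ index the chosen constraints belonging to $Q$. Every labelling of the edges meeting $V_0$ that satisfies the constraints at $V_0$ extends to all edges. This holds because the remaining vertex sums total zero and the complete graph on $V\setminus V_0$ is connected.

Restriction is thus a surjective map between nonempty affine spaces, so it preserves the uniform distribution. The size of its target does not depend on the shares. The labels for different $Q$ are conditionally independent, and the claim follows. ∎

Let $I$ be the set of pairs $(\kappa,\sigma)$, where $\kappa$ is a constraint and $\sigma$ is a satisfying assignment of its scope. A solution $\omega$ of (1) gives the vector $v(\omega)\in\{0,1\}^I$ indicating its restrictions to the scopes.

Let $L$ be the space of symmetric $I\times I$ matrices $W$ such that:

1. $W_{(\kappa,\sigma),(\kappa',\sigma')}=0$ whenever $\sigma$ and $\sigma'$ disagree on a common variable;
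2. for each $i\in I$, the sum $\sum_\sigma W_{(\kappa,\sigma),i}$ is independent of $\kappa$.

Every matrix $v(\omega)v(\omega)^{\mathsf T}$ lies in $L$.

Conversely, suppose $0\ne vv^{\mathsf T}\in L$ with $v$ complex. By the first condition, for each $\kappa$ at most one $v_{\kappa,\sigma}$ is nonzero. By the second, $\sum_\sigma v_{\kappa,\sigma}$ is independent of $\kappa$. Since $v\neq0$, exactly one $v_{\kappa,\sigma}$ is nonzero for each $\kappa$. These assignments agree on overlaps, so they form a solution. Hence $L$ contains no rank-one matrix if (1) is unsolvable.

Define a rational $I^2\times I^2$ matrix $\mathsf M$ as follows. For $i_j=(\kappa_j,\sigma_j)$, consider the assignments to the union of the four scopes that satisfy $\kappa_1,\dots,\kappa_4$. Such assignments exist, since each of the distinct constraints among these has an edge variable that occurs in none of the others. The $((i_1,i_2),(i_3,i_4))$ entry of $\mathsf M$ is the fraction of these assignments that restrict to $\sigma_1,\dots,\sigma_4$. Each entry is computed by an enumeration of bounded size.

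The reduction computes a rational basis of
$$E=L\cap(\text{column space of }\mathsf M)$$
and outputs the tensor $T$ with this basis as its slices, together with $r=\dim E$. If $E=0$, it outputs the $2\times2\times1$ identity matrix instead. This takes polynomial time.

If (1) is unsolvable, then $\underline R(T)>r$ by Lemma 4(b).

If (1) is solvable, Lemma 6 gives
$$\mathsf M=\mathbb E\big[(v\otimes v)(v\otimes v)^{\mathsf T}\big],\qquad v=v(\omega).$$
The column space of this positive semidefinite matrix is the span of the vectors $v\otimes v$ that occur with positive probability. All of them lie in $L$. So $E$ is nonzero and spanned by rational rank-one matrices, and $T$ has rank $r$ over $\mathbb Q$. ∎

## 4. A rigid configuration of points

The algebra in Theorem 1 will be a weighted initial degeneration of $m$ general points; compare [EV] for the standard grading. This section shows that, infinitesimally, the degeneration determines the points up to the obvious symmetries.

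### 4.1. An additive construction

Let $p$ be a large prime. Put
$$n=p-1,\qquad \Gamma=\mathbb F_p^3\times\mathbb F_p^3,\qquad m=|\Gamma|=p^6,\qquad H=0\times\mathbb F_p^3.$$
Write $\bar g\in\mathbb F_p^3$ for the first component of $g\in\Gamma$. Let $a_i=(0;i,i^2,i^3)$ for $0\le i\le n$, and let $\mathcal A=\{a_0,\dots,a_n\}$. Note that $a_0=0$. Newton's identities give:

**(B)** A sum of three elements of $\mathcal A$ determines them as a multiset.

**Lemma 7.** *There is a set $Y\subset\Gamma\setminus H$ such that the sums $g+a$, for $g\in Y$ and $a\in\mathcal A$, are distinct, and such that the following hold for every $Y'\subset Y$ with $|Y\setminus Y'|\le1$.*

*(Y1) Every $s\in\Gamma$ equals $h+h'$ for some distinct $h,h'\in Y'$.*

*(Y2) For every $v\in Y-Y$ there is an $h$ with $h,h+v,h+2v\in Y'$.*

*(Y3) For every $v\in Y-Y$ and all $e,e'\notin\mathcal A\cup(v+\mathcal A)$, there is an $h$ with $h,h+v\in Y'$ and $h+e,\ h+e'\notin H\cup(Y+\mathcal A)$.*

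*Proof.* Choose a uniformly random function $\varphi:\mathbb F_p^3\to\mathbb F_p$, and set
$$\tilde Y=\{(\zeta;\varphi(\zeta),\beta,\beta'):\zeta\in\mathbb F_p^3,\ \beta,\beta'\in\mathbb F_p\}.$$
Every element of $\Gamma$ is uniquely of the form $\tilde y+a$ with $\tilde y\in\tilde Y$ and $a\in\mathcal A$. Toss an independent fair coin for each $(\zeta,\beta,\beta')$. Let $Y$ consist of the elements of $\tilde Y\setminus H$ whose coin shows heads. The random data over different $\zeta$ are independent.

Call $v$ *admissible* if $\bar v\ne0$ or the fourth coordinate of $v$ is zero. Every element of $Y-Y$ is admissible. Letting $v$ range over all admissible vectors gives a fixed list of $O(p^{18})$ requirements. It suffices to find, for each requirement with $Y'=Y$, two witnesses that use disjoint subsets of $Y$.

Fix a requirement and try $h=(\zeta;\varphi(\zeta),0,0)$. In the three cases, success depends only on the data over
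$$J_\zeta=\{\zeta,\bar s-\zeta\},\qquad\{\zeta,\zeta+\bar v,\zeta+2\bar v\},\qquad\{\zeta,\zeta+\bar v,\zeta+\bar e,\zeta+\bar e'\},$$
respectively. Discard the values of $\zeta$ with $0\in J_\zeta$. In case (Y1), also discard the value with $2\zeta=\bar s$.

For each remaining $\zeta$, the required elements lie in $\tilde Y$ with probability at least $p^{-2}$. Given this, it suffices to prescribe at most four coins. In case (Y3) we prescribe heads at $h$ and $h+v$, and tails at the $\tilde Y$-components of $h+e$ and $h+e'$. These prescriptions are compatible by the hypothesis on $e,e'$. So each trial succeeds with probability at least $1/(16p^2)$.

Each $J_\zeta$ meets $J_{\zeta'}$ for at most $16$ values of $\zeta'$. We can therefore select at least $p^3/20$ trials with disjoint sets $J_\zeta$. These trials are independent, so the probability of fewer than two successes is $e^{-\Omega(p)}$. A union bound completes the proof. ∎

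### 4.2. Weights

Let $S$ be the polynomial ring in the $N=n+|Y|$ variables $x_1,\dots,x_n$ and $y_g$, $g\in Y$. We also write $x_0=1$, which has weight $0$. Give the variables the weights
$$w(y_g)=\tfrac12,\qquad w(x_i)=\tfrac13+\tfrac16\left(-\tfrac12\right)^i\quad(1\le i\le n).$$
The weights of $x_1,\dots,x_n$ are distinct and lie in $[\frac14,\frac38]$, and
$$w(x_1)=\tfrac14,\qquad |w(x_n)-w(x_{n-1})|=2^{-(n+1)}.\tag{2}$$
The monomials $y_gy_h$, $y_gx_1^2$ and $x_{i-1}x_i^2$ for $2\le i\le n$ all have weight $1$.

Define $\chi(x_i)=a_i$ and $\chi(y_g)=g$, and extend $\chi$ additively to monomials. The monomials of weight less than $1$ are the $y_gx_i$ with $0\le i\le n$, together with certain monomials of degree at most three in $x_1,\dots,x_n$. By (B) and Lemma 7, $\chi$ is injective on them. Let $\Lambda\subset H\cup(Y+\mathcal A)$ be their image. Property (B) also gives
$$\chi(f)\notin\Lambda\quad\text{for every cubic monomial $f$ in $x_1,\dots,x_n$ with }w(f)\ge1.\tag{3}$$

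Let $\mathcal B$ consist of all monomials of weight less than $1$ and, for each $s\notin\Lambda$, one monomial $y_hy_{h'}$ with $h+h'=s$. Then $\chi:\mathcal B\to\Gamma$ is a bijection.

Let $\mathcal P\subset(\mathbb C^N)^m$ be the open set of $m$-tuples of points on which $\mathcal B$ restricts to a basis of functions. For $P\in\mathcal P$ and a monomial $f\notin\mathcal B$ of weight $1$, there is a unique polynomial
$$F_f=f-\sum_{b\in\mathcal B}\lambda_{f,b}(P)\,b$$
vanishing on $P$. The $F_f$ form a basis of the polynomials that vanish on $P$ and involve only weights at most $1$. Let $Q(P)$ be the span of their weight-one parts. It determines, and is determined by, the value of the regular map
$$\Phi(P)=\big(\lambda_{f,b}(P)\big)_{w(f)=w(b)=1}.$$

Let $U$ be the unipotent group of affine transformations that add to each variable a linear combination of $1$ and the variables of strictly smaller weight. Its Lie algebra $\mathfrak u$ has as a basis the derivations $z'\partial_z$, where $z$ is a variable, $z'$ is a variable or $1$, and $w(z')<w(z)$. Put $u=\dim U$.

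An element of $U$ changes each monomial only by terms of lower weight. So $U$ preserves the span of $\mathcal B$, preserves $\mathcal P$, and leaves $\Phi$ invariant.

Finally, let $P_0$ consist of the points $(\psi(\chi(z)))_z$, one for each character $\psi$ of $\Gamma$. For $s\in\Gamma$, write $[s]$ for the function $\psi\mapsto\psi(s)$. A monomial $f$ restricts to $[\chi(f)]$ on $P_0$. Hence $P_0\in\mathcal P$.

### 4.3. Rigidity

**Proposition 8.** *(a) The kernel of $d\Phi$ at $P_0$ has dimension at most $u+1$.*

*(b) No nonzero element of $\mathfrak u$ annihilates $Q(P_0)$.*

*Proof.* (a) A tangent vector $\xi$ assigns a velocity to each point of $P_0$. For $F\in S$, let $\xi F$ be the resulting function of directional derivatives on $P_0$. Expand
$$\xi z=z\sum_{\gamma\in\Gamma}\theta_\gamma(z)[\gamma]$$
for each variable $z$. The numbers $\theta_\gamma(z)$ are linear coordinates for $\xi$. Extending each $\theta_\gamma$ additively to monomials, we have $\xi f=\sum_\gamma\theta_\gamma(f)[\chi(f)+\gamma]$.

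Differentiating the identity $F_f|_P=0$ gives $\xi F_f=\sum_b d\lambda_{f,b}(\xi)\,b$. Suppose $d\Phi(\xi)=0$. Then $\xi F$ lies in the span of $\{[s]:s\in\Lambda\}$ for every $F$ of weight at most $1$ that vanishes on $P_0$. Applied to binomials, this gives
$$\theta_\gamma(f)=\theta_\gamma(f')\quad\text{if } w(f),w(f')\le1,\ \ \chi(f)=\chi(f'),\ \ \chi(f)+\gamma\notin\Lambda.\tag{4}$$

Fix $\gamma$ and write $\theta=\theta_\gamma$. Put $Y'=\{g\in Y:g+\gamma\notin\mathcal A\}$. Since the sums $g+a$ are distinct, $|Y\setminus Y'|\le1$.

*Step 1: $\theta(y_g)$ takes a constant value $c$ for $g\in Y'$.*

Suppose $g,g+v,g',g'+v\in Y'$. Then $e=g+v+\gamma$ and $e'=g'+v+\gamma$ satisfy the hypothesis of (Y3). Take the resulting $h$, and apply (4) to the pair $y_{g+v}y_h$, $y_gy_{h+v}$ and to the corresponding pair for $g'$. This gives
$$\theta(y_{g+v})-\theta(y_g)=\theta(y_{h+v})-\theta(y_h)=\theta(y_{g'+v})-\theta(y_{g'}).$$
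So this difference is a function $\ell(v)$ of $v\in Y'-Y'$ alone. By (Y2), $2v\in Y'-Y'$ and $\ell(2v)=2\ell(v)$. As $\ell$ takes finitely many values, $\ell=0$.

*Step 2: two consequences.*

By (Y1) and (4),
$$\theta(f)=2c\quad\text{if }w(f)\le1\text{ and }\chi(f)+\gamma\notin\Lambda.\tag{5}$$
Moreover,
$$\theta(f)=c\quad\text{if }f\in\{x_0,x_1,\dots,x_n,x_1^2\}\text{ and }\chi(f)+\gamma\notin\mathcal A.\tag{6}$$
To prove (6), use (Y3) with $v=0$ and $e=e'=\chi(f)+\gamma$, and apply (5) to $y_hf$.

*Step 3: the case $\gamma=0$.*

Here $Y'=Y$. By (B) and (6), $2\theta(x_1)=c$. By (3) and (5), $\theta(x_{i-1})+2\theta(x_i)=2c$ for $i\ge2$. So $\theta_0$ is determined by $c$.

*Step 4: the case $\gamma\ne0$.*

We first show that $c=0$. If $\gamma\notin\mathcal A$, apply (6) to $f=1$. If $\gamma=a_l$ with $l\ne0$, then (B) shows that (6) applies to both $x_1$ and $x_1^2$. Thus $\theta(x_1)=c=2\theta(x_1)$, and again $c=0$.

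If $\theta(y_g)\ne0$, then $g\notin Y'$. So $\gamma=\chi(x_l)-\chi(y_g)$ for some $0\le l\le n$, and $w(x_l)<w(y_g)$.

If $\theta(x_i)\ne0$, then (6) gives $\gamma=a_l-a_i$ for some $l\neq i$. By (B), at most one $i$ has this property. Suppose $w(x_l)>w(x_i)$, and take a monomial $f=x_{j-1}x_j^2$ with $j\geq2$ that is divisible by $x_i$. By (3),
$$\chi(f)+\gamma=\chi(fx_l/x_i)\notin\Lambda.$$
Then (5) gives $\theta(f)=0$. This is impossible, because $\theta(f)$ is $\theta(x_i)$ or $2\theta(x_i)$. Hence $w(x_l)<w(x_i)$.

We have shown that, for $\gamma\ne0$, the coordinate $\theta_\gamma(z)$ vanishes unless $\gamma=\chi(z')-\chi(z)$ for a basis element $z'\partial_z$ of $\mathfrak u$. This leaves at most $u$ coordinates, and Step 3 contributes one more parameter.

(b) Suppose $\delta\in\mathfrak u$ annihilates $Q(P_0)$. For $g\in Y$, property (Y1) gives a binomial $y_g^2-y_hy_{h'}\in Q(P_0)$ with $h,h'\ne g$. The derivation $\delta$ sends every variable into $\mathbb C[x_1,\dots,x_n]$. Comparing coefficients of $y_g$ therefore gives $\delta y_g=0$.

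By (Y1), every weight-one monomial is congruent modulo $Q(P_0)$ to some $y_hy_{h'}$. So $\delta$ annihilates every weight-one monomial. Applying it to $y_gx_1^2,\ x_1x_2^2,\ \dots,\ x_{n-1}x_n^2$ in turn gives $\delta=0$. ∎

## 5. Proof of Theorem 1

### 5.1. The algebra

We work in a chart of the smoothable component of the Hilbert scheme, described by multiplication matrices. The use of a contracting torus action on it follows the Białynicki-Birula approach of [J]. No result from that theory is needed.

For $P\in\mathcal P$, let $\mu(P)=(M_z)_z$ be the matrices of multiplication by the variables on the functions on $P$, in the basis $\mathcal B$. Let $\mathcal H$ be the closure of $\mu(\mathcal P)$ in the affine space of $N$-tuples of matrices. It is irreducible, of dimension at most $mN$.

Every $M\in\mathcal H$ is a commuting tuple satisfying $b(M)\cdot1=b$ for all $b\in\mathcal B$. So if $I_M=\{F\in S:F(M)=0\}$, the algebra $S/I_M$ has basis $\mathcal B$. Its structure tensor $T_M$ has slices $b(M)$, $b\in\mathcal B$. For $M=\mu(P)$ the algebra is $\mathbb C^m$, so $\underline R(T_M)\le m$ on all of $\mathcal H$. Equality holds because one slice is the identity.

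Two groups act on $\mathcal H$.

*The torus.* Scaling each variable $z$ by $t^{w(z)}$ defines an action of $\mathbb C^*$, after passing to a finite cover to clear denominators. The coefficient of $b'$ in $M_zb$ is a coordinate of weight $w(zb)-w(b')$. It is constant on $\mathcal H$ if $zb\in\mathcal B$. Otherwise $w(zb)\ge1\ge w(b')$. Thus all coordinates of negative weight vanish on $\mathcal H$, and
$$\pi(M)=\lim_{t\to0}t\cdot M$$
defines a morphism $\mathcal H\to\mathcal H$. It sets the positive-weight coordinates to zero. Apart from constants, the coordinates of $\pi\mu(P)$ are exactly the components of $\Phi(P)$.

*The group $U$.* For $g\in U$, let $\rho(g)$ be the matrix of $F\mapsto F\circ g$ on the span of $\mathcal B$. Then
$$\mu(gP)_z=\rho(g)^{-1}\,(z\circ g)(\mu(P))\,\rho(g).$$
This formula extends the action to $\mathcal H$, with $I_{gM}=\{F:F\circ g\in I_M\}$. The map $\pi$ is $U$-invariant because $\Phi$ is.

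List $z_0=1,\ z_1=x_1,\ z_2,\dots,z_N$ in order of nondecreasing weight, and put $M_{z_0}=\mathrm{Id}$. Define
$$\Delta_k(M)=\det\big(\operatorname{tr}(M_{z_i}M_{z_j})\big)_{0\le i,j\le k},\qquad\Delta=\Delta_1\cdots\Delta_N.$$
Each $\Delta_k$ is $U$-invariant and is homogeneous of weight $2\sum_{i\le k}w(z_i)$. For real $P\in\mathcal P$, the value $\Delta_k(\mu(P))$ is the Gram determinant of linearly independent real vectors. So $\Delta$ is not identically zero on $\mathcal H$.

**Proposition 9.** *For general $P\in\mathcal P$, the point $M^0=\pi\mu(P)$ has trivial stabilizer in $U$, and*
$$\{M\in\mathcal H:\pi(M)=M^0,\ \Delta(M)=0\}=U\cdot M^0.\tag{7}$$

*Proof.* The ideal $I_{M^0}$ contains $Q(P)$. It contains no nonzero polynomial involving only weights less than $1$. An element of the Lie algebra of the stabilizer preserves this ideal and lowers weights, so it annihilates $Q(P)$. The conclusion of Proposition 8(b) is an open condition on $P$. So for general $P$ the stabilizer is finite, and hence trivial because $U$ is unipotent.

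Orbits of unipotent groups on affine varieties are closed [Bo, Proposition 4.10]. Thus $U\cdot M^0$ is closed, smooth and irreducible, of dimension $u$.

By Proposition 8(a), the closure of $\pi(\mathcal H)$ has dimension at least $mN-u-1$. The hypersurface $\{\Delta=0\}\subset\mathcal H$ has dimension at most $mN-1$. By the theorem on fibre dimensions, the left side of (7) has dimension at most $u$ for general $P$.

This set contains $M^0$, since $\Delta$ has positive weight. It is closed and stable under the connected groups $\mathbb C^*$ and $U$, and so is each of its irreducible components. Each component therefore contains the limit point $M^0$, and hence contains $U\cdot M^0$. Comparing dimensions proves (7). ∎

Rational points are dense in $\mathcal P$. Fix a rational $P$ as in Proposition 9, and let $T=T_{M^0}$.

### 5.2. Every smoothing follows the weights

Put $\mathcal O=\mathbb C[[\varepsilon]]$. Let $K$ be the field of Puiseux series, with valuation normalized by $\operatorname{val}\varepsilon=1$.

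**Proposition 10.** *Let $M(\varepsilon)=\mu(P(\varepsilon))$ with $P(\varepsilon)\in\mathcal P(K)$. Suppose that $M(\varepsilon)$ has entries in $\mathcal O$ and that $M(0)=M^0$. Then:*

*(a) $2^{n-1}\le\operatorname{val}\Delta_1(M(\varepsilon))<\infty$.*

*(b) For some $\eta\in\mathcal O$, every eigenvalue of $M_{x_1}(\varepsilon)-\eta\,\mathrm{Id}$ has valuation at least $2^{n-2}$.*

*Proof.* The weight-zero coordinates are constant on $U\cdot M^0\cong U$. So we can choose $u$ positive-weight coordinates $\phi=(\phi_1,\dots,\phi_u)$ that form local coordinates on this orbit at $M^0$. They vanish at $M^0$.

By the formal implicit function theorem, there is $g(\varepsilon)\in U(\mathcal O)$ with $g(0)=1$ and $\phi(g(\varepsilon)M(\varepsilon))=0$. Replace $M(\varepsilon)$ by $g(\varepsilon)M(\varepsilon)$. This does not change any $\Delta_k$. Since $x_1$ is the variable of least weight, it only translates the eigenvalues of $M_{x_1}$ by a common element of $\mathcal O$.

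Let $\alpha$ be the minimum of $\operatorname{val}\kappa(M(\varepsilon))/w(\kappa)$ over all coordinates $\kappa$ of positive weight $w(\kappa)$. We have $\alpha>0$ because $M(0)=M^0$. Also $\alpha<\infty$. Otherwise every $M_z(\varepsilon)$ would strictly raise weights and so be nilpotent, whereas the joint eigenvalues are $m$ distinct points.

Use the torus action to define $M'(\varepsilon)=\varepsilon^{-\alpha}\cdot M(\varepsilon)$. Its entries have nonnegative valuation, and its reduction $M'(0)\in\mathcal H$ satisfies
$$\pi(M'(0))=M^0,\qquad M'(0)\ne M^0,\qquad\phi(M'(0))=0.$$

We claim that $\Delta(M'(0))\ne0$. Otherwise, by (7), the points $t\cdot M'(0)$ would lie in $U\cdot M^0\cap\{\phi=0\}$. They differ from $M^0$ and tend to it as $t\to0$. This contradicts the choice of $\phi$.

By homogeneity, it follows that
$$\operatorname{val}\Delta_k(M(\varepsilon))=2\alpha\sum_{i\le k}w(z_i)\qquad(0\le k\le N).$$
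The left sides are integers, because $M(\varepsilon)$ has entries in $\mathcal O$. Taking differences shows that $2\alpha w(z)\in\mathbb Z$ for every variable $z$. By (2), $2\alpha\cdot2^{-(n+1)}$ is then a positive integer, so
$$\alpha\ge2^n.$$

Now $\operatorname{val}\Delta_1(M(\varepsilon))=\alpha/2$, which proves (a). The matrix $M_{x_1}(\varepsilon)$ is conjugate to $\varepsilon^{\alpha/4}M'_{x_1}(\varepsilon)$, and the eigenvalues of $M'_{x_1}(\varepsilon)$ have nonnegative valuation. This proves (b). ∎

### 5.3. From border decompositions to smoothings

The last step is the standard passage from minimal border rank to smoothings [BL], keeping track of valuations.

Let $T(\varepsilon)$ be a polynomial curve with $T(0)=T$ and with rank at most $m$ over $K$. A border decomposition divided by $\varepsilon^q$ is such a curve. So is a curve as in the definition of error degree, because the set of tensors of rank at most $m$ is constructible.

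The slices $L_b$ of $T(\varepsilon)$ satisfy $L_b(0)=b(M^0)$. A decomposition with $m$ terms writes them as
$$L_b=CD_bB,$$
where $B$ and $C$ are $m\times m$ matrices over $K$ and the $D_b$ are diagonal. Since $L_1\equiv\mathrm{Id}\pmod\varepsilon$, the matrices $B$, $C$ and $D_1$ are invertible. For each variable $z$, put
$$X_z=L_1^{-1}L_z=B^{-1}D_1^{-1}D_zB.$$
These matrices have entries in $\mathcal O$, reduce to $M^0_z$, and are simultaneously diagonalizable over $K$. Let $P(\varepsilon)$ be their $m$-tuple of joint eigenvalues.

The matrix $V$ with columns $b(X)\cdot1$, $b\in\mathcal B$, is congruent to the identity modulo $\varepsilon$. So the matrices $b(X)$ are linearly independent, which means that $P(\varepsilon)\in\mathcal P(K)$. Moreover $\mu(P(\varepsilon))=(V^{-1}X_zV)_z$. Thus Proposition 10 applies.

*Degeneration order.* Suppose $T(\varepsilon)$ comes from a border decomposition of order $q$. Then we may instead write $\varepsilon^qL_b=CD_bB$, with all entries of $B$, $C$ and $D_b$ in $\mathbb C[\varepsilon]$. The diagonal entries of $D_1^{-1}D_{x_1}$ are still the eigenvalues of $X_{x_1}$. By Proposition 10(b),
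$$\varepsilon^q(L_{x_1}-\eta L_1)=C\,D_1\,(D_1^{-1}D_{x_1}-\eta\,\mathrm{Id})\,B\equiv0\pmod{\varepsilon^{2^{n-2}}}.$$
Modulo $\varepsilon$, the matrix $L_{x_1}-\eta L_1$ sends $1$ to $x_1-\eta(0)\ne0$. Hence $q\ge2^{n-2}=2^{p-3}$.

*Error degree.* Suppose $T(\varepsilon)$ has degree $d$. Then
$$(\det L_1)^2\,\Delta_1=(\det L_1)^2\big(m\operatorname{tr}X_{x_1}^2-(\operatorname{tr}X_{x_1})^2\big)$$
is a polynomial in $\varepsilon$ of degree at most $2md$. By Proposition 10(a), it is nonzero and vanishes to order at least $2^{n-1}$. Hence $d\ge2^{n-2}/m=2^{p-3}/m$.

This proves Theorem 1. ∎
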